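\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\M}{\mathfrak{M}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\RG}{R\Gamma}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\vdim}{\operatorname{vdim}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\scp}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

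\title[Strange duality for tautological bundles]{Strange duality for tautological bundles: higher cohomology and the stack of coherent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend strange duality on a smooth curve from theta line bundles to their products with arbitrary tautological bundles, and from global sections to all cohomology groups. The dual of the stack of rank-$r$ bundles at level $k\ge2$ turns out to be the stack of all coherent sheaves of rank $k$; vector bundles do not suffice. The proof rests on a vanishing theorem for this stack, which we obtain from a Hecke correspondence and a descending induction on the rank. We also prove a vanishing theorem for products of any number of index bundles, valid for every simple group.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Throughout, $C$ denotes a complex curve, smooth and projective of genus $g\ge2$, with canonical bundle $K$. We fix integers $r\ge1$, $k\ge2$ and a line bundle $\Lambda$ of degree $d$ on $C$. Let $\M$ be the stack of rank-$r$ bundles with determinant $\Lambda$, let $\Coh_{k,e}$ be the stack of coherent sheaves of rank $k$ and degree $e$, and let $\Bun_{k,e}\subset\Coh_{k,e}$ be the open substack of vector bundles.

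\smallskip
\noindent\textbf{Notation:} We write $E$ and $F$ for the universal sheaves on $\M\times C$ and $\Coh_{k,e}\times C$, and $\pi_!$ for the derived direct image along $C$. The theta line bundles are
\[
\cL=\det(\pi_!E)^{-1},\qquad
\Theta=\det\big(\pi_!(F\otimes(\cO^{r-1}\oplus\Lambda))\big)^{-1};
\]
thus $\Theta$ has level $r$. The Schur functor of a partition $\nu$ is $S_\nu$, and $\nu^t$ is the transposed partition.
\smallskip

When $\chi(E\otimes F)=0$, the strange duality theorem of Belkale \cite{Be} and Marian and Oprea \cite{MO} gives an isomorphism
\begin{equation}\label{classical}
H^0(\M,\cL^k)^\vee\simeq H^0(\Bun_{k,e},\Theta).
\end{equation}
These line bundles have no higher cohomology, and the dimension of \eqref{classical} is given by the Verlinde formula.

Teleman and Woodward \cite{TW}, on the stack, and Trapeznikova \cite{Tr}, on parabolic moduli spaces, extended the Verlinde formula to the products of $\cL^k$ with the tautological bundles $\pi_!(S_\nu E\otimes K^{\frac12})$. These products do have higher cohomology, and the formulas compute only its Euler characteristic. In this paper we show that the cohomology groups themselves obey strange duality. Let $\nu_1,\dots,\nu_m$ be arbitrary partitions, and choose $e$ so that $\chi(E\otimes F)=\sum_a|\nu_a|$. Then for every $i$
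\begin{multline}\label{introdual}
H^i\Big(\M,\ \cL^k\otimes\bigotimes_{a=1}^m\pi_!(S_{\nu_a}E\otimes K^{\frac12})\Big)^\vee\\
\simeq H^{m-i}\Big(\Coh_{k,e},\ \Theta\otimes\bigotimes_{a=1}^m\pi_!(S_{\nu_a^t}F\otimes K^{\frac12})\Big).
\end{multline}
If there is no such $e$, the left-hand side vanishes. There is no restriction on the number of factors or on the size of the partitions. Our main result is Theorem \ref{main}, of which \eqref{introdual} is a special case.

The plan of the proof is as follows. Both sides of \eqref{introdual} can be recovered from the direct images of $\cL^k\otimes E^{\boxtimes n}$ and $\Theta\otimes F^{\boxtimes n}$ on $C^n$. First, we estimate how the cohomology jumps when points collide, and deduce that the derived dual of the first direct image is a reflexive sheaf.

Next, we show that the second direct image is a reflexive sheaf as well. This is the main step, and it is false on $\Bun_{k,e}$. On $\Coh_{k,e}$, a Hecke correspondence kills every Schur functor with more than $r$ columns. For the remaining ones, we pass from sheaves of rank $k$ to sheaves of rank $k+1$ with a section. We repeat this until the rank is so large that torsion no longer contributes.

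Finally, two reflexive sheaves need only be compared in codimension one. There at most two points collide, and the comparison is the known duality for parabolic line bundles.

\subsection{Remarks}
The duality \eqref{classical} was proved at level one in \cite{BNR}; see \cite{DT} for the general conjecture. Its parabolic version is due to Oudompheng \cite{Ou}, following Nakanishi and Tsuchiya \cite{NT} in genus $0$. It treats global sections of the bundles $\cL^k\otimes\bigotimes_aS_{\lambda_a}E_{x_a}$, for fixed distinct points $x_a$ and diagrams $\lambda_a$ in an $r\times k$ rectangle. This theorem and Teleman's Borel--Weil--Bott theorem \cite{Te1} are our two inputs, and we do not reprove them. For $n<k+r$ our theorem follows from them quite directly. Its main content lies in the range $n\ge k+r$, where sheaves with torsion enter.

The direct images on $C^n$ were used in \cite{TW} to define the index. Hecke correspondences are central to the computations of Euler characteristics in \cite{TW,ST,Tr}; their version for coherent sheaves goes back to Laumon \cite{La}. Bundles with a section were used by Thaddeus \cite{Th} to prove the Verlinde formula. Our use of commutative algebra along the diagonals is modelled on Haiman's work \cite{Ha}.

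Individual cohomology groups of tautological bundles were studied at nonpositive level by Xu \cite{Xu}, and on Quot schemes of points by Marian, Oprea and Sam \cite{MOS}. Vanishing theorems for symmetric powers of the tangent complex appear in \cite{FT,HL}. Our Theorem \ref{allG} treats arbitrary tensor products of index bundles, under a bound on the level which does not depend on the number of factors.

Two limitations should be stated. We do not treat the level $k=1$. Also, the duality in full generality is a statement about stacks; we pass to moduli spaces in \S\ref{spaces}, under additional hypotheses.

\subsection{The formula for rank 1}\label{rankone}
Take $r=1$ and $\Lambda=\cO$. Then $\M$ is a point, and Theorem \ref{main} becomes a closed formula. For every partition $\lambda$ and every perfect complex $A$ on $C$,
\[
\RG\big(\Coh_{k,e},\ \Theta\otimes S_\lambda(\pi_!(F\otimes A))\big)\simeq S_{\lambda^t}\big(\RG(C,A)\big),\qquad e=k(g-1)+|\lambda|.
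\]
The answer does not depend on $k$.

This case shows why torsion must be allowed. Let $A=\cO_x$ be a skyscraper sheaf and let $\lambda=(1^{k+1})$. The right-hand side is one-dimensional. On the left we have the derived exterior power $\bigwedge^{k+1}F_x$, which is zero on $\Bun_{k,e}$. All the cohomology thus comes from sheaves with torsion.

\subsection{Contents of the paper}
In \S\ref{prelim} we state the results we use. In \S\ref{mainsec} we formulate the main theorem and study collisions of points on the stacks of vector bundles. The vanishing theorem for coherent sheaves occupies \S\ref{cohsec}. In \S\ref{last} we complete the proof, pass to moduli spaces, and prove the vanishing theorem for simple groups.

\section{Preliminaries}\label{prelim}

\subsection{Tautological complexes}
The stack $\Coh_{k,e}$ is smooth of dimension $k^2(g-1)$. It is exhausted by quasi-compact open substacks whose complements have arbitrarily large codimension. Tensor products, duals, Schur functors and restrictions are always derived. In particular, the fibre $F_x$ at $x\in C$ is a perfect complex of rank $k$ and Tor-amplitude $[-1,0]$. For a line bundle $A$ on $C$ we set
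\[
P(A)=\pi_!(F\otimes A)^\vee\simeq\pi_!(F^\vee\otimes A^{-1}\otimes K)[1].
\]
This complex also has Tor-amplitude $[-1,0]$.

We denote by $q$ the projection from a product of one of our stacks with a variety onto that variety. The projection formula for perfect complexes shows that the derived fibre of $Rq_*\cG$ at a point is the cohomology of the restriction of $\cG$ over that point.

\subsection{The Borel--Weil--Bott theorem}\label{bwbsec}
Consider bundles of rank $N$ at level $l\ge1$, and put $\kappa=N+l$. For a dominant weight $\lambda$ of $GL_N$, let $b_i=\lambda_i+N-i$. We call $\lambda$ \emph{regular} if the $b_i$ are distinct modulo $\kappa$, and then set
\[
\ell(\lambda)=\sum_{i<j}\Big\lfloor\frac{b_i-b_j}{\kappa}\Big\rfloor.
\]
We call $\lambda$ \emph{integrable} if $\lambda_1-\lambda_N\le l$, that is, if it is regular with $\ell(\lambda)=0$.

\begin{theorem}[{\cite{Te1}, \cite[\S1]{TW}}]\label{bwb}
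Let $(Y,L,U)$ be either $(\M,\cL^k,E)$, with $(N,l)=(r,k)$, or $(\Bun_{k,e},\Theta,F)$, with $(N,l)=(k,r)$. Let $\lambda_1,\dots,\lambda_m$ be dominant weights of $GL_N$.
\begin{enumerate}
\item For distinct points $x_a$, the complex $\RG(Y,L\otimes\bigotimes_aS_{\lambda_a}U_{x_a})$ vanishes unless all $\lambda_a$ are regular. In that case it is concentrated in degree $\sum_a\ell(\lambda_a)$.
\item The complex $Rq_*(L\otimes S_{\lambda_1}U\boxtimes\dots\boxtimes S_{\lambda_m}U)$ on $C^m$ is perfect.
\end{enumerate}
\end{theorem}

Part (1) is proved in \cite{Te1} for simply connected groups; see \cite[\S3]{Xu} for a nontrivial determinant. For $\Bun_{k,e}$, pull back along the tensor product map from the product of a fixed-determinant stack and the Picard stack in degree $0$. This map is a torsor under the stack of $\mu_k$-bundles, so the original cohomology is a direct summand of the new one. The pullback is an exterior product whose second factor is a positive line bundle, and that factor has no higher cohomology.

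\subsection{The theta section}\label{thetasec}
Assume that
\begin{equation}\label{ndef}
n:=\chi(E\otimes F)=kd+re+rk(1-g)\ \ge\ 0.
\end{equation}
On $\M\times\Bun_{k,e}$ we have $\det(\pi_!(E\otimes F))^{-1}\simeq\cL^k\boxtimes\Theta$; see \cite[\S1]{Ou}. Points $x_1,\dots,x_n$ and covectors $\xi_i\in(E\otimes F)_{x_i}^\vee$ define a map $\pi_!(E\otimes F)\to\cO^n$. Its fibre is locally a map between vector bundles of equal rank, so it has a canonical determinant. This determinant is linear in each $\xi_i$ and alternating in the pairs $(x_i,\xi_i)$. It therefore defines an anti-invariant section
\[
\theta\in H^0\big(\M\times\Bun_{k,e}\times C^n,\ (\cL^k\boxtimes\Theta)\otimes(E\otimes F)^{\boxtimes n}\big).
\]

Restrict $\theta$ to a configuration consisting of distinct points $x_a$ with multiplicities $n_a$. It takes values in the product of the spaces
\[
\textstyle\bigwedge^{n_a}(E\otimes F)_{x_a}=\bigoplus_{|\lambda|=n_a}S_\lambda E_{x_a}\otimes S_{\lambda^t}F_{x_a}.
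\]
Its components give maps
\begin{equation}\label{parabolic}
H^0\Big(\M,\cL^k\otimes\bigotimes_aS_{\lambda_a}E_{x_a}\Big)^\vee\longrightarrow H^0\Big(\Bun_{k,e},\Theta\otimes\bigotimes_aS_{\lambda_a^t}F_{x_a}\Big).
\end{equation}

\begin{theorem}[\cite{Ou}]\label{oud}
If every $\lambda_a$ has at most $r$ rows and at most $k$ columns, then \eqref{parabolic} is an isomorphism.
\end{theorem}

To match this with the statement in \cite{Ou}, choose flags in $E_{x_a}$ and $F_{x_a}$. They determine a quotient $Q_a$ of $(E\otimes F)_{x_a}$ with a basis indexed by the boxes of $\lambda_a$. The Borel--Weil theorem identifies $S_{\lambda_a}E_{x_a}\otimes S_{\lambda_a^t}F_{x_a}$ with the sections of $\det Q_a$ on the product of the flag varieties. Our component of $\theta$ then becomes the theta function of $\ker(E\otimes F\to\bigoplus Q_a)$. This is the section used in \cite{Ou}, where it is labelled by the complementary diagrams.

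\subsection{Two facts from commutative algebra}

\begin{lemma}\label{acyclic}
Let $\cN$ be a perfect complex on a smooth variety, with derived fibres in degrees $\le0$. Let $Z_i$ be the closed set where the fibre has cohomology in some degree $\le-i$. If $\codim Z_i\ge i$ for all $i\ge1$, then $\cN$ is a sheaf. If $\codim Z_i\ge i+2$ for all $i\ge1$, then this sheaf is reflexive.
\end{lemma}

\begin{proof}
At a point of codimension $c$, the minimal free model of $\cN$ has length at most $c$. Suppose that $\cN$ has cohomology in negative degrees, and localize at a generic point of the support of that cohomology. It then has finite length, which contradicts the acyclicity lemma \cite{PS}. Under the second hypothesis the length is at most $\max(0,c-2)$. The depth is then at least $\min(2,c)$, which is reflexivity.
\end{proof}

\begin{lemma}\label{depth}
Let $Z$ be a closed substack of a quasi-smooth derived stack $Y$, and let $\cG$ be a perfect complex of Tor-amplitude $\ge-a$. Then $H^i_Z(Y,\cG)=0$ for $i<\vdim Y-\dim Z-a$.
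\end{lemma}

\begin{proof}
In a smooth chart, $Y$ is the derived zero locus of $b$ functions on a smooth variety, in which $Z$ has codimension at least $\vdim Y+b-\dim Z$. By the Koszul complex, the direct image of $\cG$ has Tor-amplitude $\ge-a-b$. It remains to note that local cohomology of a vector bundle vanishes below the codimension.
\end{proof}

\section{Main result and collisions of points}\label{mainsec}

\subsection{Main result}
For $n$ as in \eqref{ndef}, consider the complexes
\[
\cV_n=Rq_*(\cL^k\otimes E^{\boxtimes n}),\qquad \cW_n=Rq_*(\Theta\otimes F^{\boxtimes n})
\]
on $C^n$. The first direct image is taken along $\M$ and the second along $\Coh_{k,e}$. Both are equivariant for the symmetric group $\Sigma_n$.

\begin{theorem}\label{main}
Let $r\ge1$ and $k\ge2$. Then $\cV_n^\vee$ and $\cW_n$ are reflexive coherent sheaves placed in degree $0$, and $\theta$ induces a $\Sigma_n$-equivariant isomorphism
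\[
\cV_n^\vee\simeq\cW_n\otimes\sgn.
\]
If $n<k+r$, one may replace $\Coh_{k,e}$ by $\Bun_{k,e}$.
\end{theorem}

An integer $n\ge0$ has the form \eqref{ndef} exactly when $n\equiv kd\pmod r$. Otherwise the centre of $SL_r$ acts nontrivially on $\cL^k\otimes E^{\boxtimes n}$, and $\cV_n=0$. So the theorem covers all cases.

\begin{corollary}\label{maincor}
Let $A,A_1,\dots,A_m$ be perfect complexes on $C$, and write $A^*=A^\vee\otimes K[1]$.
\begin{enumerate}
\item For partitions $\nu_1,\dots,\nu_m$ of total size $n$,
\[
\RG\Big(\M,\cL^k\otimes\bigotimes_a\pi_!(S_{\nu_a}E\otimes A_a)\Big)^\vee\simeq
\RG\Big(\Coh_{k,e},\Theta\otimes\bigotimes_a\pi_!(S_{\nu_a^t}F\otimes A_a^*)\Big).
\]
\item For a partition $\lambda$ of $n$,
\[
\RG\big(\M,\cL^k\otimes S_\lambda(\pi_!(E\otimes A))\big)^\vee\simeq
\RG\big(\Coh_{k,e},\Theta\otimes S_{\lambda^t}(\pi_!(F\otimes A^*))\big).
\]
\end{enumerate}
\end{corollary}

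\begin{proof}
For (1), pull back the isomorphism of Theorem \ref{main} along the partial diagonal $C^m\to C^n$ with multiplicities $|\nu_a|$. Take the isotypic component of type $(\nu_a)$ for the group $\prod\Sigma_{|\nu_a|}$. Tensoring with $\sgn$ transposes partitions. Now tensor with $\boxtimes_aA_a^*$ and apply Serre duality on $C^m$. For (2), tensor with $(A^*)^{\boxtimes n}$, apply equivariant Serre duality on $C^n$, and take the isotypic component of type $\lambda$.
\end{proof}

Taking $A_a=K^{\frac12}$ gives \eqref{introdual}. Since $\cO_p^*\simeq\cO_p$, part (1) also allows parabolic factors $S_\mu E_p$, with no restriction on $\mu$.

\subsection{Lengths of weights}
We keep the notation of \S\ref{bwbsec}, and write $V$ for the standard representation of $GL_N$.

\begin{lemma}\label{lengths}
\begin{enumerate}
\item A regular partition $\lambda$ satisfies $\ell(\lambda)\le(N-1)\lfloor|\lambda|/\kappa\rfloor$.
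\item Let $\lambda$ be integrable, let $m\ge1$, and let $\mu$ be a regular highest weight of $S_\lambda V\otimes(V^\vee)^{\otimes m}$. Then $\ell(\mu)\le m-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The residues of the $b_i$ modulo $\kappa$ are distinct, so their sum is at least $\binom N2$. Since $\sum b_i=|\lambda|+\binom N2$, we get $\sum_i\lfloor b_i/\kappa\rfloor\le\lfloor|\lambda|/\kappa\rfloor$. All $b_j$ are nonnegative, and hence $\ell(\lambda)\le(N-1)\sum_i\lfloor b_i/\kappa\rfloor$.

(2) We have $\mu_j=\lambda_j-t_j$ with $t_j\ge0$ and $\sum t_j=m$. Put $c_j=b_j-t_j$. As $\mu$ is regular, $\ell(\mu)$ counts the triples $(i,j,s)$ with $i<j$, $s\ge1$ and $c_i-c_j>s\kappa$. For such a triple,
\[
c_j<c_i-s\kappa\le b_i-s\kappa<b_j,
\]
where the last inequality holds because $\lambda$ is integrable. The integers $b_i-s\kappa$ are pairwise distinct. So for a given $j$ there are at most $\max(0,t_j-1)$ triples, and we sum over $j$.
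\end{proof}

\subsection{Duality with sections over the stack of bundles}
Let $\cW_n^\circ$ be the direct image of $\Theta\otimes F^{\boxtimes n}$ along $\Bun_{k,e}$.

\begin{proposition}\label{reflexive}
The complex $\cV_n^\vee$ is a reflexive sheaf, and $\theta$ induces an isomorphism $\cV_n^\vee\simeq\mathcal H^0(\cW_n^\circ)\otimes\sgn$.
\end{proposition}

\begin{proof}
Consider the stratum of $C^n$ where the points have multiplicities $n_a$, and put $t=\sum_a\lfloor n_a/(k+r)\rfloor$. By Theorem \ref{bwb} and Lemma \ref{lengths}(1), the fibres of $\cV_n$ on this stratum lie in degrees $[0,(r-1)t]$. If $t\ge1$, the codimension of the stratum is
\[
\sum_a(n_a-1)\ge(k+r-1)t\ge(r-1)t+2.
\]
So $\cV_n^\vee$ is a reflexive sheaf by Lemma \ref{acyclic}. The complex $\cW_n^\circ$ is perfect with fibres in degrees $\ge0$. Hence $\mathcal H^0(\cW^\circ_n)$ is locally the kernel of a map of vector bundles, and is reflexive too.

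By the K\"unneth formula, $\theta$ is a map $\cV_n^\vee\to\cW_n^\circ$, equivariant up to $\sgn$. It suffices to show that it is an isomorphism on the open set of configurations with at least $n-1$ distinct points, whose complement has codimension at least $2$. There only the partitions $(1)$, $(2)$ and $(1,1)$ occur. For $r\ge2$ they are integrable on both sides. For $r=1$ the only exception is the pair $\bigwedge^2E$, $\Sym^2F$; the first is zero, and the second is not regular.

Thus both complexes are vector bundles on this open set. On fibres, $\theta$ is a direct sum of copies of the maps \eqref{parabolic}. These are isomorphisms by Theorem \ref{oud}.
\end{proof}

The second part of Lemma \ref{lengths} gives the starting point of our induction.

\begin{proposition}\label{bunvanish}
Let $x_a$ be distinct points, let $\lambda_a$ be partitions with at most $r$ columns, and let $A_1,\dots,A_m$ be line bundles on $C$. Then
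\[
H^i\Big(\Bun_{k,e},\ \Theta\otimes\bigotimes_aS_{\lambda_a}F_{x_a}\otimes\bigotimes_{b=1}^mP(A_b)\Big)=0\qquad\text{for }i>0.
\]
\end{proposition}

\begin{proof}
We may assume that each $\lambda_a$ has at most $k$ rows, so that it is integrable. Let $\cN$ be the direct image of $\Theta\otimes\bigotimes_aS_{\lambda_a}F_{x_a}\otimes(F^\vee)^{\boxtimes m}$ on $C^m$. Take $y\in C^m$ with $j$ distinct coordinates, some of which may be among the $x_a$. By Theorem \ref{bwb} and Lemma \ref{lengths}(2), the fibre of $\cN$ at $y$ lies in degrees $[0,m-j]$. Such points form a locus of codimension $m-j$, so $\cN^\vee$ is a sheaf by Lemma \ref{acyclic}. By Serre duality, the group in question is dual to $H^{-i}(C^m,\cN^\vee\otimes\boxtimes_bA_b)$, which vanishes for $i>0$.
\end{proof}

\section{Vanishing on the stack of coherent sheaves}\label{cohsec}

The goal of this section is Theorem \ref{cohvanish}. We keep $r$ and $\Lambda$ fixed and let $k$ and $e$ vary; relation \eqref{ndef} is not assumed.

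Let $S$ be a smooth variety with maps $x_a\colon S\to C$. In the applications, $S$ is a point or $C^n$. We call a complex on $\Coh_{k,e}\times S$ \emph{standard} if it has the form
\[
\cG=\Theta\otimes\bigotimes_aS_{\lambda_a}F_{x_a}\otimes\bigotimes_{b=1}^mP(A_b)
\]
for partitions $\lambda_a$ and line bundles $A_b$. Its \emph{size} is $\sum_a|\lambda_a|$. The factors $P(A_b)$ do not count towards the size.

\subsection{Sheaves with torsion}

\begin{lemma}\label{torsion}
If $\cG$ is standard of size less than $k+r$, then restricting it to $\Bun_{k,e}\times S$ does not change $Rq_*\cG$.
\end{lemma}

\begin{proof}
We use the weight argument of \cite{Te2}. Let $Y_t$ be the stratum of sheaves whose torsion subsheaf $T$ has length $t\ge1$, and write $F'=F/T$. It is smooth of codimension $kt$, with normal bundle $N_t=\Ext^1(T,F')$. These codimensions tend to infinity, so it suffices to show that the cohomology with supports in each $Y_t$ vanishes.

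The local cohomology of $\cG$ along $Y_t$ has an exhaustive filtration with quotients
\[
\cG|_{Y_t}\otimes\det N_t\otimes\Sym^jN_t\,[-kt],\qquad j\ge0.
\]
Over the stack of pairs $(T,F')$, the stratum $Y_t$ is the classifying stack of the vector bundle $\Hom(F',T)$. The direct image to this stack of pairs is Lie algebra cohomology, which introduces further factors $\bigwedge^p\Hom(F',T)^\vee$.

Let $\Gm$ scale $T$. It acts trivially on the stack of pairs, so only weight zero contributes to cohomology. The line bundles $\Theta$ and $\det N_t$ have weights $-rt$ and $-kt$. Each $F_{x_a}$ has weights $0$ and $1$. The weights of $P(A_b)$, $N_t$ and $\Hom(F',T)^\vee$ are nonpositive. Hence all weights are at most $\sum|\lambda_a|-(k+r)t<0$. This proves the vanishing over every quasi-compact open set of pairs, and therefore globally.
\end{proof}

\subsection{Hecke correspondence}

\begin{lemma}\label{hecke}
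For $i>r$ and arbitrary points $x,y_1,\dots,y_m$ of $C$, not necessarily distinct,
\[
\RG\big(\Coh_{k,e},\ \Theta\otimes\Sym^iF_x\otimes F_{y_1}\otimes\dots\otimes F_{y_m}\big)=0.
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the stack of exact sequences
\[
0\to F'\to F\to\tau\otimes\cO_x\to0,
\]
where $\tau$ is a line. It has projections $p\colon\mathcal H\to\Coh_{k,e}$ and $p'\colon\mathcal H\to\Coh_{k,e-1}\times B\Gm$. The map $p'$ is the vector bundle stack associated with $R\Hom(\tau\otimes\cO_x,F')[1]\simeq\tau^{-1}\otimes F'_x$. In particular, $\mathcal H$ is smooth of dimension $\dim\Coh_{k,e}+k-1$.

Locally on $\Coh_{k,e}$, write $F_x=[B_1\to B_0]$ with $\operatorname{rk}B_0-\operatorname{rk}B_1=k$. In the bundle of one-dimensional quotients of $B_0$, the stack $\mathcal H$ is the zero locus of the map $B_1\to\tau$. It has the expected codimension, so the Koszul complex resolves its structure sheaf. The twists $\tau^{i-j}$ with $0\le j\le\operatorname{rk}B_1$ have no higher direct images. Therefore $Rp_*\tau^i=\Sym^iF_x$, and we must compute the cohomology of
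\[
\tau^i\otimes p^*(\Theta\otimes F_{y_1}\otimes\dots\otimes F_{y_m})
\]
on $\mathcal H$.

Push forward along $p'$ and count powers of $\tau$. We have $p^*\Theta\simeq p'^*\Theta\otimes\tau^{-r}$. Each $F_y$ is an extension of $\tau\otimes(\cO_x)_y$ by $F'_y$, so it contributes weights $0$ and $1$. The complex $Rp'_*\cO=\Sym(\tau\otimes F_x'^\vee)$ has nonnegative weights. Thus all weights are at least $i-r>0$, and there are no $\Gm$-invariants.
\end{proof}

\subsection{Raising the rank}

\begin{lemma}\label{raise}
Let $\cG$ be standard on $\Coh_{k,e}\times S$, with partitions $\lambda_a$, and let $i$ be an integer. There exist a degree $e'$ and a complex $\cG'$ on $\Coh_{k+1,e'}\times S$ such that:
\begin{enumerate}
\item $R^iq_*\cG\simeq R^iq_*\cG'$;
\item $\cG'$ is a finite iterated extension of direct summands of complexes $\cG''\otimes q^*J[j]$. Here $j\ge0$, $J$ is a vector bundle on $S$, and $\cG''$ is standard with partitions $\mu_a\subset\lambda_a$.
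\end{enumerate}
\end{lemma}

\begin{proof}
Choose a line bundle $B$ on $C$ of degree $-D$, where $D\gg0$, and put $e'=e-D$. Let $Y$ be the derived stack of triples $(\widetilde F,\tau,s)$, where $\widetilde F\in\Coh_{k+1,e'}$, $\tau$ is a line, and $s\colon\tau\otimes B\to\widetilde F$ is any map. Thus
\[
Y=\operatorname{Spec}\Sym P(B^{-1})\big/\Gm\ \xrightarrow{\ f\ }\ \Coh_{k+1,e'}.
\]
This stack is quasi-smooth. For every $w$, the complex $Rf_*\tau^w$ is either zero or a symmetric power of $P(B^{-1})$.

Let $\widetilde\cG$ be the complex on $Y\times S$ obtained by substituting $\operatorname{Cone}(s)$ for $F$ in every factor of $\cG$, including $\Theta$. Set $\cG'=Rf_*\widetilde\cG$.

We first prove (2), by examining the three kinds of factors.
\begin{itemize}
\item The line bundle $\Theta$ of the cone is that of $\widetilde F$, times a power of $\tau$.
\item The complex $S_\lambda(\operatorname{Cone}(s)_x)$ has a finite filtration with quotients $S_\mu\widetilde F_x\otimes S_{\lambda/\mu}(\tau\otimes B_x[1])$, where $\mu\subset\lambda$. The second factor lies in degree $|\mu|-|\lambda|\le0$.
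\item For $D$ large we have $H^0(B\otimes A_b)=0$. The complex $P(A_b)$ of the cone is then an extension of that of $\widetilde F$ by $\tau^{-1}\otimes H^1(B\otimes A_b)^\vee$, placed in degree $0$.
\end{itemize}
Applying $Rf_*$ turns each power of $\tau$ into a summand of a tensor power of $P(B^{-1})$. This proves (2). The same description shows that $\widetilde\cG$ has Tor-amplitude $\ge-(m+\sum|\lambda_a|)$, a bound independent of $D$.

For (1), let $Y^\circ\subset Y$ be the open substack where $s$ is injective. It is the smooth stack of exact sequences
\[
0\to\tau\otimes B\to\widetilde F\to F\to0.
\]
So it is the vector bundle stack over $\Coh_{k,e}\times B\Gm$ associated with $\tau\otimes R\Hom(F,B)[1]$. The weight-zero part of the direct image of its structure sheaf is $\cO$, and $\widetilde\cG$ restricts to the pullback of $\cG$. Hence the direct image of $\widetilde\cG|_{Y^\circ\times S}$ on $S$ is $Rq_*\cG$.

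On the complement $Z=Y\setminus Y^\circ$, the map $s$ lands in the torsion of $\widetilde F$. Sheaves with torsion of length $t\ge0$ have codimension $(k+1)t$, and each of them admits a $t$-dimensional space of such maps. So $\dim Z\le\dim\Coh_{k+1,e'}-1$, and
\[
\vdim Y-\dim Z\ \ge\ \chi(\widetilde F\otimes B^{-1})=kD+e+(k+1)(1-g).
\]
By Lemma \ref{depth}, for $D$ large the local cohomology of $\widetilde\cG$ along $Z\times S$ vanishes in degrees $i$ and $i+1$. This proves (1).
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{cohvanish}
For all $n$ and $e$, the direct images along $\Coh_{k,e}$ satisfy
\[
R^iq_*(\Theta\otimes F^{\boxtimes n})=0\qquad\text{for }i>0.
\]
\end{theorem}

\begin{proof}
We first prove two assertions about standard complexes $\cG$ of size at most $n$.
\begin{enumerate}
\item[(a)] All the sheaves $R^iq_*\cG$ are coherent.
\item[(b)] Suppose that $S$ is a point, the $x_a$ are distinct, and each $\lambda_a$ has at most $r$ columns. Then $H^i(\Coh_{k,e},\cG)=0$ for $i>0$.
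\end{enumerate}
We use descending induction on $k$, for all $e$ and all numbers of factors $P(A_b)$ at once. If $k+r>n$, Lemma \ref{torsion} reduces both assertions to $\Bun_{k,e}$. There (a) follows from Theorem \ref{bwb}(2), and (b) is Proposition \ref{bunvanish}. Lemma \ref{raise} deduces the assertions in rank $k$ from those in rank $k+1$, because it neither enlarges the partitions nor shifts a complex into higher degrees.

Now consider the derived fibre of $\cN=Rq_*(\Theta\otimes F^{\boxtimes n})$ at a point of $C^n$. It is a direct sum of complexes $\RG(\Coh_{k,e},\Theta\otimes\bigotimes_aS_{\lambda_a}F_{x_a})$ with distinct $x_a$. Suppose that the first row of some $\lambda_a$ has length $u>r$. Then $S_{\lambda_a}F_{x_a}$ is a summand of $\Sym^uF_{x_a}\otimes F_{x_a}^{\otimes(|\lambda_a|-u)}$, and the complex vanishes by Lemma \ref{hecke}. Otherwise (b) applies. So the fibre has no cohomology in positive degrees.

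Choose local coordinates $z_1,\dots,z_n$ at the point, and let $\cN_j$ be the derived quotient of the stalk of $\cN$ by $z_1,\dots,z_j$. By (a), the exact sequences
\[
H^i(\cN_{j-1})\xrightarrow{z_j}H^i(\cN_{j-1})\to H^i(\cN_j)
\]
consist of finitely generated modules. For $i>0$ we have $H^i(\cN_n)=0$. Nakayama's lemma, applied $n$ times, gives $H^i(\cN_0)=0$.
\end{proof}

\section{Proof of Theorem \ref{main} and further results}\label{last}

\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{cohvanish}, $\cW_n$ has no cohomology in positive degrees. We claim that $F^{\boxtimes n}$ is a sheaf on $\Coh_{k,e}\times C^n$, of depth at least $k$ along the complement of $\Bun_{k,e}\times C^n$.

Take a point of this complement in a smooth chart, not necessarily closed. Let $s$ be the number of indices $i$ for which $x_i$ lies in the support of the torsion. The corresponding $s$ factors of $F^{\boxtimes n}$ have free resolutions of length one, and the other factors are free. So $F^{\boxtimes n}$ has a free model of length at most $s$. The point has codimension at least $k+s$, since having torsion is a condition of codimension $k$ and the support of the torsion is finite. The claim follows from Lemma \ref{acyclic} and the Auslander--Buchsbaum formula.

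Since $k\ge2$, sections extend uniquely from $\Bun_{k,e}$ to $\Coh_{k,e}$. Hence $\cW_n=\mathcal H^0(\cW_n^\circ)$, and Proposition \ref{reflexive} gives the isomorphism. The last sentence of the theorem is Lemma \ref{torsion}. \qed

\subsection{Moduli spaces}\label{spaces}
We begin with a duality between spaces of sections of vector bundles on the semistable loci.

\begin{corollary}
Let $\lambda$ be any partition of $n$, and let $A$ be a line bundle of sufficiently negative degree. Then
\[
H^0\big(\M^{ss},\cL^k\otimes S_\lambda R^1\pi_*(E\otimes A)\big)^\vee\simeq
H^0\big(\Bun_{k,e}^{ss},\Theta\otimes S_{\lambda^t}\pi_*(F\otimes A^{-1}\otimes K)\big).
\]
\end{corollary}

\begin{proof}
Apply Corollary \ref{maincor}(2) to $A[1]$ and take $H^0$. In both stacks of bundles the unstable locus has codimension at least $2$. On the right we have a space of sections over $\Coh_{k,e}\times C^n$. By the preceding proof, it does not change when we restrict to $\Bun_{k,e}^{ss}\times C^n$. On the left, $\pi_!(E\otimes A)[1]$ is a vector bundle outside a locus of codimension at least $n+2$, and its Schur functor has Tor-amplitude $\ge-n$. By Lemma \ref{depth} we may remove this locus, and then the rest of the unstable locus.
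\end{proof}

Next we return to the setting of \cite{Tr}. Let $\Lambda=\cO$, fix $p\in C$, and let $\mu_1>\dots>\mu_r\ge0$ with $\mu_1-\mu_r<k$. Put $c_i=(\mu_i-|\mu|/r)/k$, and assume that no nonempty proper subset of the $c_i$ has an integral sum. On the stack of bundles with a full flag at $p$, let $\cL(k;\mu)$ be the line bundle whose direct image on $\M$ is $\cL^k\otimes S_\mu E_p$. Its stable locus is a $\mu_r$-gerbe over the smooth projective moduli space $P_0(c)$; here $\mu_r$ denotes the centre of $SL_r$.

Let $\nu_1,\dots,\nu_m$ be partitions with at most $r$ rows, and suppose that $n=|\mu|+\sum|\nu_a|$ is divisible by $r$. Then
\[
\cG=\cL(k;\mu)\otimes\bigotimes_a\pi_!(S_{\nu_a}E\otimes K^{\frac12})
\]
descends to $P_0(c)$. Up to the normalization of the universal bundle, which shifts the weight $\mu$, these are the complexes whose Euler characteristics are computed in \cite{Tr}.

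\begin{corollary}\label{parcor}
Suppose that $\sum_a(\nu_{a,1}-\nu_{a,r})\le r(g-1)$, or that $k$ is sufficiently large for the given $c$ and $\nu_a$. Then, with $e=k(g-1)+n/r$,
\[
H^i(P_0(c),\cG)^\vee\simeq H^{m-i}\Big(\Coh_{k,e},\ \Theta\otimes S_{\mu^t}F_p\otimes\bigotimes_a\pi_!(S_{\nu_a^t}F\otimes K^{\frac12})\Big).
\]
\end{corollary}

\begin{proof}
By Corollary \ref{maincor}(1), it suffices to show that the unstable parabolic strata do not contribute. As in Lemma \ref{torsion}, this holds if $\cG$, tensored with the determinant of the normal bundle, has only negative weights for a destabilizing cocharacter of each stratum; see \cite[\S9]{Te2} and \cite[\S1]{TW}.

Let $E'\subset E$ be the first step of the parabolic Harder--Narasimhan filtration, of rank $s$. Take the rational cocharacter with weight $1-s/r$ on $E'$ and $-s/r$ on $E/E'$. The weight of $\cL(k;\mu)$ is $-k\operatorname{pardeg}E'<0$. The weight of the determinant of the normal bundle is the Euler characteristic of the sheaf of parabolic maps $E'\to E/E'$. This sheaf has negative degree, so the weight is less than $-s(r-s)(g-1)$. The weights of $S_\nu E$ are at most $(\nu_1-\nu_r)s(r-s)/r$.

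Under the first hypothesis the sum is negative. Under the second it is negative because $\operatorname{pardeg}E'$ has a positive lower bound depending only on $c$.
\end{proof}

\subsection{A vanishing theorem for all simple groups}
The estimate behind Proposition \ref{bunvanish} has an analogue in every type. Let $G$ be simple and simply connected, with dual Coxeter number $h$ and half-sum of positive roots $\rho$. Normalize the invariant form so that long roots have square $2$, and put $\kappa=k+h$.

Theorem \ref{bwb} holds on $\Bun_G$ for all $k\ge0$ \cite{Te1,TW}, where $\cL$ is the positive generator of the Picard group. Now $\lambda$ is regular if $\scp{\lambda+\rho}\alpha\notin\kappa\mathbb Z$ for all roots $\alpha$, and $\ell(\lambda)=\sum_{\alpha>0}\lfloor\scp{\lambda+\rho}\alpha/\kappa\rfloor$. We write $E_\nu$ for the universal bundle in the representation of highest weight $\nu$.

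\begin{theorem}\label{allG}
Let $k\ge0$, and suppose that $\scp{\nu_a}{2\rho}<k+h$ for $a=1,\dots,m$. Then for all vector bundles $A_a$ on $C$,
\[
H^i\Big(\Bun_G,\ \cL^k\otimes\bigotimes_{a=1}^m\pi_!(E_{\nu_a}\otimes A_a)\Big)=0\qquad\text{for }i>m.
\]
If all $A_a$ are twisted by a sufficiently negative line bundle, the cohomology is concentrated in degree $m$. The same holds on $\M$, with $G=SL_r$.
\end{theorem}

\begin{proof}
We claim that every regular dominant weight satisfies
\begin{equation}\label{height}
\kappa\,\ell(\lambda)\le\scp\lambda{2\rho}.
\end{equation}
Write $\lambda+\rho=w(\mu+\rho)+\kappa\gamma$, with $\mu$ integrable, $\gamma$ in the coroot lattice, and $w$ an element of the Weyl group, of length $p$. Then $\ell(\lambda)=\scp\gamma{2\rho}-p$. Setting $\psi=\rho-w\rho$, we obtain
\[
\scp\lambda{2\rho}-\kappa\,\ell(\lambda)=\big(\scp{w\mu}{2\rho}+kp\big)+\big(hp-\scp\psi{2\rho}\big).
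\]
At most $p$ of the numbers $\scp{w\mu}\alpha$ with $\alpha>0$ are negative, and each is at least $-k$. So the first bracket is nonnegative.

For the second, $\psi$ is a sum of $p$ distinct roots, hence a weight of $\bigwedge^p\mathfrak g$. By Kostant's theorem \cite{Ko}, the eigenvalues of the Casimir operator on $\bigwedge^p\mathfrak g$ are at most $p$ times its eigenvalue $2h$ on $\mathfrak g$. Hence $|\psi+\rho|^2-|\rho|^2\le2hp$. Since $|\rho-\psi|=|\rho|$, the left-hand side equals $2\scp\psi{2\rho}$. This proves \eqref{height}.

Let $\cN$ be the direct image of $\cL^k\otimes\boxtimes_aE_{\nu_a}$ on $C^m$. Where $u$ points collide, each highest weight $\lambda$ that occurs satisfies $\scp\lambda{2\rho}<u\kappa$. If it is regular, then $\ell(\lambda)\le u-1$ by \eqref{height}. Lemma \ref{acyclic} shows that $\cN^\vee$ is a sheaf. The group in the statement is dual to $H^{m-i}(C^m,\cN^\vee\otimes\boxtimes_a(A_a^\vee\otimes K))$. This vanishes for $i>m$, and Serre's vanishing theorem gives the second assertion.
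\end{proof}

In the range of the second assertion, the index formula of \cite{TW} therefore computes, up to sign, the dimension of a single vector space.

\begin{corollary}
Let $r\ge2$ and $d$ be coprime. Let $M$ be the moduli space of stable bundles with determinant $\Lambda$, and let $\cO(1)$ be the ample generator of its Picard group. Then $H^i(M,T_M^{\otimes m}(j))=0$ for $i>0$, $j\ge1$ and $0\le m\le(r-1)(g-1)$.
\end{corollary}

\begin{proof}
The bundle $\cO(j)$ pulls back to $\cL^{jr}$, and $T_M$ pulls back to the restriction of $\pi_!(\operatorname{ad}E)[1]$. For the adjoint representation, $\scp\nu{2\rho}=2r-2<jr+r$. So Theorem \ref{allG} gives the vanishing on $\M$. For the cocharacters in the proof of Corollary \ref{parcor}, the weights of $\operatorname{ad}E$ are at most $1$. Since $m\le s(r-s)(g-1)$, the unstable strata do not contribute.
\end{proof}

\end{document}
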